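\documentclass[a4paper,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{Id}}

\title[Weak isomorphism of analytic diffeomorphisms]{Weak isomorphism of analytic diffeomorphisms and deterministic skew products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Two measure-preserving systems are weakly isomorphic, in the sense of Sinai, if each is a factor of the other. We determine the complexity of the corresponding classification problem. Weak isomorphism of ergodic systems is a complete analytic equivalence relation, and the factor relation is a complete analytic quasi-order. This holds already for real-analytic area-preserving diffeomorphisms of the two-torus. In particular, weak isomorphism is strictly harder than isomorphism, and it does not reduce to any action of a Polish group.

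Our diffeomorphisms are models of skew products over an irrational rotation. We control their factor maps by adapting the return time method that Carrasco-Vargas used for deterministic $[T,T^{-1}]$ systems.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
This paper is about the classification of ergodic transformations up to weak isomorphism. We write $T\preceq S$ when $T$ is a factor of $S$, and we call $S$ and $T$ \emph{weakly isomorphic} when
\[
T\preceq S\quad\text{and}\quad S\preceq T.
\]
Sinai \cite{Si} introduced this relation and proved that entropy classifies Bernoulli shifts up to weak isomorphism, several years before Ornstein \cite{Or} did the same for isomorphism. The two relations are different in general \cite{Po,Ru}. Kwiatkowski, Lema\'nczyk and Rudolph showed that they differ even for smooth and for real-analytic diffeomorphisms of the torus \cite{KLR92,KLR94}.

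Classification problems are compared by Borel reducibility. Given binary relations $E$ and $E'$ on standard Borel spaces, $E$ \emph{reduces} to $E'$ if some Borel map $f$ satisfies $x\mathrel{E}y\iff f(x)\mathrel{E'}f(y)$. An analytic equivalence relation is \emph{complete} if every analytic equivalence relation reduces to it, and complete analytic quasi-orders are defined in the same way \cite{LR}. This is much stronger than being complete analytic as a set of pairs.

A good deal is known about isomorphism of ergodic transformations. It is not classifiable by countable structures \cite{FW04} and it is not Borel \cite{FRW}. The second fact persists for smooth and real-analytic diffeomorphisms of $\T^2$ \cite{FW22,BK23}. On the other hand, isomorphism is the orbit equivalence relation of a Polish group action, and the question posed in \cite[\S 1.3]{Banff} is whether it is the most complex relation of this kind. The analogous problems for conjugacy of minimal homeomorphisms were solved recently \cite{D1,D2}.

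We solve the corresponding problem for weak isomorphism, where no group action provides an upper bound. The best lower bound that we know of is that weak isomorphism is not classifiable by countable structures, which follows from \cite{FW04} (see \cite{Ke10}). Our main result says that its complexity is the largest possible. Let $\mathcal A$ be the set of ergodic, area-preserving, real-analytic diffeomorphisms of $\T^2$ with zero measure-theoretic entropy.

\begin{maintheorem}[Theorem \ref{thm:complete-section}]\label{thm:complete}
On $\mathcal A$, the factor relation is a complete analytic quasi-order and weak isomorphism is a complete analytic equivalence relation. The same holds on the set of all ergodic transformations, and on the set of mixing transformations of any given entropy $h\in[0,\infty]$.
\end{maintheorem}

Thus weak isomorphism on $\mathcal A$ is exactly as hard as isomorphism of separable Banach spaces \cite{FLR}. The dimension cannot be lowered, since a diffeomorphism of the circle that preserves length is an isometry. The statement about $\mathcal A$ comes from the following coding of trees, by which we mean connected graphs without cycles.

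\begin{maintheorem}[Theorem \ref{thm:trees-section}]\label{thm:trees}
There is a Borel map $G\mapsto\Phi_G$ from trees on $\N$ to $\mathcal A$ such that $\Phi_G\preceq\Phi_H$ if and only if $G$ embeds in $H$, and $\Phi_G$ is isomorphic to $\Phi_H$ if and only if $G$ is isomorphic to $H$.
\end{maintheorem}

These results separate weak isomorphism from isomorphism in several ways.

\begin{maintheorem}[Theorem \ref{thm:consequences-section}]\label{thm:consequences}
Some element of $\mathcal A$ has a weak isomorphism class which is not Borel. Weak isomorphism on $\mathcal A$ does not reduce to the orbit equivalence relation of any Borel action of a Polish group, so it is strictly above isomorphism of ergodic transformations. Moreover, isomorphism of countable graphs reduces to isomorphism on $\mathcal A$ by a map whose values are all weakly isomorphic.
\end{maintheorem}

Our main tool comes from the work of Carrasco-Vargas \cite{CV} on the Rokhlin cocycle extensions
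\begin{equation}\label{eq:skew}
R_\alpha\rtimes_\tau T\colon(\theta,x)\mapsto(\theta+\alpha,T^{\tau(\theta)}(x)),
\end{equation}
where $\tau=\pm1$ on the two halves of the circle. He proves that the skew product determines $T$ up to isomorphism and inversion. His method is to iterate the conjugacy equation along return times of the rotation at which the ergodic sum of $\tau$ equals $1$, and then to take a limit. He also shows, by his ``frequency trick'', that for suitable Liouville angles the orbits are nearly periodic for very long times, whatever $T$ is.

We use these two phenomena together. We replace $\tau$ by a series of coboundaries whose ergodic sums along certain return times converge to $1$ in measure. The limit argument then applies to noninvertible factor maps, and it produces no inversion. The near periodicity lets us build analytic models for a whole compact family of fiber transformations, with one angle and one cocycle. This leaves us free to code trees by transformations that have no smooth structure.

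\begin{remark}
The other ingredients also have known sources. The use of return times in \cite{CV} goes back to proofs of ergodicity for cylinder flows such as \cite{AaK}, and the general theory of the extensions \eqref{eq:skew} is developed in \cite{LL}. Series of coboundaries are a standard way to build cocycles, as in \cite{KLR92,KLR94}. Our models are obtained by the conjugation method of Anosov and Katok \cite{AnK}, with the block-slide maps of Banerjee and Kunde \cite{BK19}. The coding of trees uses Rudolph's transformation with minimal self-joinings \cite{Ru}, and it follows the analysis of factors of its powers in \cite{Ru,dJR}. This coding alone gives the part of Theorem \ref{thm:complete} about abstract transformations. The skew products are needed for the statements about $\mathcal A$.
\end{remark}

\subsection{Manuscript organization}
Section \ref{sec:preliminaries} fixes notation and states the results that we quote. We construct the cocycle in Section \ref{sec:cocycle}, and we study factor maps between the skew products in Section \ref{sec:factors}. The analytic models are built in Section \ref{sec:models}. Section \ref{sec:coding}, which is independent of Sections \ref{sec:cocycle}--\ref{sec:models}, contains the coding of trees. The main theorems are deduced in Section \ref{sec:proofs}.

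\section{Preliminaries}\label{sec:preliminaries}
We write $\N=\{0,1,\dots\}$ and $\T=\R/\Z$. Lebesgue measure on $\T$ is $m_\T$, the fractional part of $t$ is $\{t\}$, and $\|t\|$ is the distance from $t$ to $\Z$. The symbol $R_t$ denotes rotation by $t$ on $\T$, and also translation by $(t,0)$ on $\T^2$ or $\C^2$.

Probability spaces are standard Borel, and maps that agree almost everywhere are identified. The group $\aut(X,\mu)$ of invertible measure-preserving transformations carries the weak topology, in which $T_n\to T$ when $f\circ T_n\to f\circ T$ for all $f\in L^2(\mu)$. It is a Polish group. On $\aut(\T^2)$, where the measure is area, this is the topology of convergence in measure. See \cite{Ke10}.

A factor map from $S\in\aut(Y,\nu)$ to $T\in\aut(X,\mu)$ is a measurable $\psi\colon Y\to X$ with $\psi_*\nu=\mu$ and $\psi\circ S=T\circ\psi$. Measure-preserving maps form a Polish space, and the last equation is a closed condition on $(\psi,S,T)$. Hence $\preceq$ and weak isomorphism are analytic. The classes of transformations in Theorem \ref{thm:complete} are Borel subsets of $\aut(\T,m_\T)$ or, in the case of $\mathcal A$, of the group of $C^\infty$ diffeomorphisms of $\T^2$.

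Let $\mathcal D$ be the group of biholomorphic maps of $\C^2$ that commute with translations by $\Z^2$, map $\R^2$ onto itself, and have Jacobian determinant $1$. We give it the topology of locally uniform convergence of maps and their inverses. It is a closed subgroup of the homeomorphism group of $\C^2$, so it is Polish. Each element of $\mathcal D$ induces a real-analytic area-preserving diffeomorphism of $\T^2$, which we denote by the same letter. Convergence in $\mathcal D$ implies convergence in $C^\infty$ and in $\aut(\T^2)$.

An embedding of graphs is an injection that preserves adjacency and nonadjacency. Between trees, every injection that preserves adjacency is an embedding, because an additional edge in the image would close a cycle. We quote the following results.

\begin{theorem}[Louveau and Rosendal \cite{LR}]\label{thm:LR}
Embeddability of trees with vertex set $\N$ is a complete analytic quasi-order.
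\end{theorem}

\begin{theorem}[Friedman and Stanley \cite{FS}]\label{thm:FS}
Isomorphism of countable graphs reduces to isomorphism of countable rooted trees.
\end{theorem}

\begin{theorem}[Rudolph \cite{Ru}]\label{thm:MSJ}
There is a mixing transformation $Q$ of $Z=[0,1)$ with Lebesgue measure, of zero entropy, with the following property. Consider an ergodic joining of finitely many copies of $Q$, and call two coordinates $z,z'$ linked if $z'=Q^kz$ almost everywhere for some $k\in\Z$. Then the classes of linked coordinates are jointly independent.
\end{theorem}

Passing to finite marginals, we see that the conclusion of Theorem \ref{thm:MSJ} also holds for ergodic joinings of countably many copies.

\section{A cocycle over a Liouville rotation}\label{sec:cocycle}
In this section we define $\alpha$ and $\tau$, and we find return times along which the ergodic sums of $\tau$ concentrate on the value $1$.

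Call a sequence $(q_n)_{n\geq1}$ of positive integers \emph{admissible} if
\begin{equation}\label{eq:admissible}
q_{n+1}\text{ is a multiple of }2^n n q_n^2,\qquad n\geq1.
\end{equation}
We fix such a sequence in this section and the next. Put
\[
\alpha_n=\sum_{k=1}^n\frac1{q_k},\qquad \alpha=\sum_{k=1}^\infty\frac1{q_k}.
\]
Then
\begin{equation}\label{eq:alpha}
q_n\alpha_n\in\Z\quad\text{and}\quad 0<\alpha-\alpha_n\leq 2/q_{n+1}.
\end{equation}
The numbers $q_n\alpha-q_n\alpha_n$ are positive and tend to zero, so $\alpha$ is irrational. Consider the step functions
\[
f_n\colon\T\to\{0,\dots,n-1\},\qquad f_n(\theta)=\lfloor n\{q_n\theta\}\rfloor.
\]
The function $f_n$ has period $1/q_n$, and on each period it climbs a staircase with $n$ steps of equal length.

\begin{proposition}\label{prop:variation}
For $k\geq1$ and $t\in\R$ we have
\begin{equation}\label{eq:variation}
m_\T(\{\theta: f_k(\theta+t)\neq f_k(\theta)\})\leq k\|q_kt\|.
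\end{equation}
If $t=r\alpha$ for an integer $1\leq r\leq q_k$, this measure is at most $2^{1-k}$.
\end{proposition}
\begin{proof}
By periodicity we may assume that $|t|=\|q_kt\|/q_k$. The two values can differ only if the arc between $\theta$ and $\theta+t$ contains one of the $kq_k$ multiples of $1/(kq_k)$. This gives \eqref{eq:variation}. By \eqref{eq:alpha} and \eqref{eq:admissible}, for $1\leq r\leq q_k$ we have $k\|q_kr\alpha\|\leq 2kq_k^2/q_{k+1}\leq2^{1-k}$.
\end{proof}

By the case $r=1$ and the Borel--Cantelli lemma, the series
\[
\tau(\theta)=\sum_{k\geq1}\bigl(f_k(\theta+\alpha)-f_k(\theta)\bigr)
\]
has finitely many nonzero terms for almost every $\theta$. It defines a measurable function $\tau\colon\T\to\Z$, whose ergodic sums are
\begin{equation}\label{eq:sums}
\tau(r,\theta)=\sum_{i=0}^{r-1}\tau(\theta+i\alpha)=\sum_{k\geq1}\bigl(f_k(\theta+r\alpha)-f_k(\theta)\bigr).
\end{equation}

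\begin{proposition}\label{prop:return-times}
Let $r_n=q_{n+1}/(nq_n)$. Then $\|r_n\alpha\|\to0$ and
\[
m_\T(\{\theta:\tau(r_n,\theta)\neq1\})\to0.
\]
\end{proposition}
\begin{proof}
Let $n\geq2$. By \eqref{eq:admissible}, $r_n$ is a multiple of $q_n$, so $r_n\alpha_n$ is an integer. Therefore
\[
r_n\alpha=\frac1{nq_n}+\delta_n \mod 1,\qquad\text{where }\delta_n=r_n(\alpha-\alpha_{n+1}).
\]
We have $0<nq_n\delta_n\leq2q_{n+1}/q_{n+2}\leq2^{-n}$. In particular $\|r_n\alpha\|\leq2/(nq_n)$. We now examine the terms of \eqref{eq:sums} with $r=r_n$.

By \eqref{eq:variation}, the terms with $k<n$ all vanish outside a set of measure at most
\[
\sum_{k<n}kq_k\frac{2}{nq_n}\leq\frac{4q_{n-1}}{q_n}\leq2^{3-n}.
\]
For $k>n$ we have $r_n\leq q_k$. By Proposition \ref{prop:variation}, these terms all vanish outside a set of measure at most $2^{1-n}$.

Finally, $f_n(\theta+1/(nq_n))=f_n(\theta)+1$ unless $f_n(\theta)=n-1$, which happens on a set of measure $1/n$. By \eqref{eq:variation}, the further shift by $\delta_n$ changes the value on a set of measure at most $nq_n\delta_n\leq2^{-n}$. Thus $\tau(r_n,\theta)=1$ outside a set of measure at most $1/n+11\cdot2^{-n}$.
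\end{proof}

\section{Factor maps between skew products}\label{sec:factors}
Here we show that passing from $T$ to $R_\alpha\rtimes_\tau T$ preserves and reflects both the factor relation and isomorphism. The skew product is defined by \eqref{eq:skew}, with $\alpha$ and $\tau$ as in Section \ref{sec:cocycle}, and it acts on $(\T\times X,m_\T\times\mu)$.

\begin{proposition}\label{prop:limit}
For every $T\in\aut(X,\mu)$ we have
\[
(R_\alpha\rtimes_\tau T)^{r_n}\to\id_\T\times T.
\]
The skew product has zero entropy, and it is ergodic if $T$ is ergodic.
\end{proposition}
\begin{proof}
Write $F=R_\alpha\rtimes_\tau T$, so that $F^{r_n}(\theta,x)=(\theta+r_n\alpha,T^{\tau(r_n,\theta)}x)$. By Proposition \ref{prop:return-times}, this map agrees with $R_{r_n\alpha}\times T$ outside a set whose measure tends to zero, and $R_{r_n\alpha}\times T\to\id_\T\times T$. This proves the convergence.

It follows that $F^{r_{n+1}-r_n}\to\id$, while $r_{n+1}-r_n\to\infty$. So $F$ is rigid, and hence it has zero entropy. An $F$-invariant function in $L^2$ is also invariant under the limit $\id_\T\times T$. If $T$ is ergodic, such a function depends only on $\theta$, and then it is constant because $\alpha$ is irrational.
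\end{proof}

\begin{theorem}\label{thm:factors}
Let $S\in\aut(Y,\nu)$ and $T\in\aut(X,\mu)$ be ergodic. Then $R_\alpha\rtimes_\tau T\preceq R_\alpha\rtimes_\tau S$ if and only if $T\preceq S$. The two skew products are isomorphic if and only if $S$ and $T$ are isomorphic.
\end{theorem}
\begin{proof}
If $\psi$ is a factor map or an isomorphism from $S$ to $T$, then $\id_\T\times\psi$ is one between the skew products.

Conversely, let $\Psi$ be a factor map from $R_\alpha\rtimes_\tau S$ to $R_\alpha\rtimes_\tau T$. For every $f\in L^2(m_\T\times\mu)$ and every $n$,
\[
f\circ\Psi\circ(R_\alpha\rtimes_\tau S)^{r_n}=f\circ(R_\alpha\rtimes_\tau T)^{r_n}\circ\Psi.
\]
Composition with $\Psi$ is an isometry between the $L^2$ spaces, so Proposition \ref{prop:limit} allows us to take the limit on both sides. Since $f$ is arbitrary, we get
\begin{equation}\label{eq:intertwining}
\Psi\circ(\id_\T\times S)=(\id_\T\times T)\circ\Psi.
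\end{equation}
Write $\Psi(\theta,y)=(\phi(\theta,y),\psi_\theta(y))$. By \eqref{eq:intertwining} and Fubini's theorem, $\psi_\theta\circ S=T\circ\psi_\theta$ for almost every $\theta$. Hence the measures $\mu_\theta=(\psi_\theta)_*\nu$ are $T$-invariant, and their average over $\theta$ is $\mu$.

Let $A\subset X$ be Borel. The ergodic averages of $\mathbf 1_A$ converge to $\mu(A)$ on a set of full $\mu$-measure. For almost every $\theta$ this set has full $\mu_\theta$-measure, and integrating the averages gives $\mu_\theta(A)=\mu(A)$. Letting $A$ run through a countable generating algebra, we find that $\mu_\theta=\mu$ for almost every $\theta$. Thus almost every $\psi_\theta$ is a factor map from $S$ to $T$.

Suppose now that $\Psi$ is invertible, and let $\psi'$ be the second coordinate of $\Psi^{-1}$. By \eqref{eq:intertwining}, $\phi$ is invariant under $\id_\T\times S$, so it depends only on $\theta$. Then $y=\psi'(\phi(\theta),\psi_\theta(y))$ almost everywhere. So almost every $\psi_\theta$ is injective on a set of full measure, and is therefore an isomorphism.
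\end{proof}

\section{Analytic models}\label{sec:models}
Our goal in this section is to choose the admissible sequence so that a given compact family of skew products has real-analytic models on $\T^2$.

For $q\geq1$, let $\mathcal S_q$ be the subgroup of $\mathcal D$ generated by the shears
\[
(\theta,x)\mapsto(\theta+a(x),x),\qquad(\theta,x)\mapsto(\theta,x+b(q\theta)),
\]
where $a$ and $b$ are real trigonometric polynomials of period $1$. Every element of $\mathcal S_q$ commutes with $R_{1/q}$ in $\mathcal D$. The next statement is a form of the block-slide technique of \cite{BK19}, and we include a proof.

\begin{proposition}\label{prop:density}
Every $g\in\aut(\T^2)$ that commutes with $R_{1/q}$ is a limit in $\aut(\T^2)$ of elements of $\mathcal S_q$.
\end{proposition}
\begin{proof}
Let $\mathcal G$ be the closure of $\mathcal S_q$ in $\aut(\T^2)$. It is a group, and it contains the shears in which $a$ and $b$ are step functions.

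Let $N\geq3q$ be a multiple of $q$. Cut $\T^2$ into $N^2$ equal squares, called $N$-cells and indexed by $(\Z/N\Z)^2$. The map $R_{1/q}$ permutes the cells. Each orbit consists of $q$ cells in one row, and adjacent cells lie in different orbits. By a \emph{cell permutation} we mean a map that permutes the cells by translations and commutes with $R_{1/q}$. If $u_1,\dots,u_s$ lie in different orbits, $(u_1\ \cdots\ u_s)$ denotes the cell permutation that cycles them and fixes all cells outside their orbits.

\emph{Step 1: $(u\ v)\in\mathcal G$ for adjacent cells $u,v$.} Let $A$ shift the row of $u$ by one cell, and let $B$ shift by one cell the $q$ columns that meet the orbit of $u$. Both belong to $\mathcal G$. Following each cell, we find
\[
ABA^{-1}B^{-1}=\bigl(u\ \ \ u\pm(1,0)\ \ \ u\pm(0,1)\bigr),
\]
where the two signs are the directions of the two shifts.

We apply this to the $2N$-cells. The union of two adjacent $N$-cells is a rectangle made of eight $2N$-cells, all in different orbits. The three-cycles above that are supported in this rectangle have supports forming a connected hypergraph on the eight cells, so they generate the alternating group of these cells. The exchange of the two $N$-cells is a product of four transpositions, so it lies in this group.

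\emph{Step 2: $(u\ v)\in\mathcal G$ whenever $u,v$ lie in different orbits.} There is a path of adjacent cells $u,u_1,\dots,u_s=v$ with no $u_i$ in the orbit of $u$. Conjugating $(u\ u_i)$ by $(u_i\ u_{i+1})$ gives $(u\ u_{i+1})$, and the claim follows from Step 1 by induction.

\emph{Step 3: every cell permutation $\pi$ agrees with an element of $\mathcal G$ outside one orbit.} Suppose that at least two orbits are not fixed pointwise by $\pi$, and take $u$ in one of them. If $\pi(u)$ lies in the orbit of $u$, compose $\pi$ on the left with $(\pi(u)\ v)$, where $v$ lies in another of these orbits. We may thus assume that $\pi(u)$ is not in the orbit of $u$. Now $(u\ \pi(u))\circ\pi$ fixes pointwise the orbit of $u$ and all the orbits that were fixed at the start. We repeat until at most one orbit remains. Note that an orbit has area $q/N^2$.

\emph{Step 4: approximation of $g$.} Let $\xi$ be the partition into $N_0$-cells, with $N_0$ a large multiple of $q$. For $E,E'\in\xi$, the sets $E\cap g^{-1}E'$ and $gE\cap E'$ have the same area. Assign to each of these sets the $N$-cells of which it contains more than half. For large $N$ these collections approximate the sets in measure as well as we wish.

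The group generated by $R_{1/q}$ acts freely on the pairs $(E,E')$, and the assignments respect this action. For one pair in each orbit, match as many cells assigned to $E\cap g^{-1}E'$ as possible with cells assigned to $gE\cap E'$. Extend the matching by $R_{1/q}$. The unmatched cells have small total area and form equally many orbits on both sides, so the matching extends to a cell permutation $\pi$. Outside a set of small area, $\pi(z)$ and $g(z)$ lie in the same element of $\xi$. Since $N_0$ and $N$ can be taken arbitrarily large, Step 3 shows that $g\in\mathcal G$.
\end{proof}

\begin{theorem}\label{thm:models}
Let $P$ be a compact metrizable zero-dimensional space, let $(X,\mu)$ be nonatomic, and let $p\mapsto T_p$ be a continuous map from $P$ to $\aut(X,\mu)$. There are an admissible sequence $(q_n)$ and a continuous map $p\mapsto\Phi_p$ from $P$ to $\mathcal D$ such that, for every $p$, the diffeomorphism $\Phi_p$ of $\T^2$ is measure-theoretically isomorphic to $R_\alpha\rtimes_\tau T_p$.
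\end{theorem}
\begin{proof}
Using a fixed isomorphism of probability spaces, we assume that $(X,\mu)=(\T,m_\T)$. Fix complete compatible metrics $d$ on $\aut(\T^2)$ and $D$ on $\mathcal D$.

The integers $q_1,\dots,q_n$ determine $\alpha_n$ and $f_n$, and hence the transformations
\[
u_{n,p}(\theta,x)=(\theta,T_p^{f_n(\theta)}x),\qquad U_{n,p}=u_{1,p}\circ\dots\circ u_{n,p}.
\]
These depend continuously on $p$, and $u_{n,p}$ commutes with $R_{1/q_n}$. We will choose locally constant maps $p\mapsto v_{n,p}\in\mathcal S_{q_n}$, and we put
\[
V_{n,p}=v_{1,p}\circ\dots\circ v_{n,p},\qquad K_{n,p}=V_{n,p}\circ U_{n,p}^{-1}\in\aut(\T^2).
\]
For $n=0$ all these products are the identity. Set $q_1=1$. Suppose that $q_1,\dots,q_n$ and the maps $v_{k,p}$ with $k<n$ have been chosen.

We first choose $v_{n,p}$. The expression $V_{n-1,p}\circ v\circ u_{n,p}^{-1}\circ U_{n-1,p}^{-1}$ is continuous in $(p,v)\in P\times\aut(\T^2)$, and it equals $K_{n-1,p}$ when $v=u_{n,p}$. By Proposition \ref{prop:density}, for each $p$ some $v\in\mathcal S_{q_n}$ brings it to distance less than $2^{-n}$ from $K_{n-1,p}$. The same $v$ works on a neighborhood of $p$. Refining these neighborhoods to a finite clopen partition of $P$, we obtain a locally constant choice with
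\begin{equation}\label{eq:cauchy-K}
d(K_{n,p},K_{n-1,p})<2^{-n},\qquad p\in P.
\end{equation}

Next we choose $q_{n+1}$. Since $v_{n,p}$ commutes with $R_{\alpha_n}$, the left side of
\begin{equation}\label{eq:cauchy-Phi}
D\bigl(V_{n,p}R_tV_{n,p}^{-1},\ V_{n-1,p}R_tV_{n-1,p}^{-1}\bigr)<2^{-n}
\end{equation}
vanishes at $t=\alpha_n$. It is continuous in $t$, and only finitely many pairs $(V_{n,p},V_{n-1,p})$ occur. So we can take a multiple $q_{n+1}$ of $2^nnq_n^2$ so large that \eqref{eq:cauchy-Phi} holds for all $p$ whenever $|t-\alpha_n|\leq2/q_{n+1}$. This completes the recursion.

By \eqref{eq:alpha}, inequality \eqref{eq:cauchy-Phi} holds at $t=\alpha$ for every $n$. Hence the limit
\[
\Phi_p=\lim_{n\to\infty}V_{n,p}R_\alpha V_{n,p}^{-1}
\]
exists in $\mathcal D$, uniformly in $p$, and it is continuous in $p$. By \eqref{eq:cauchy-K}, the sequence $K_{n,p}$ converges to some $K_p\in\aut(\T^2)$.

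Finally, $U_{n,p}R_\alpha U_{n,p}^{-1}$ is the skew product with fiber $T_p$ and cocycle $\sum_{k\leq n}(f_k\circ R_\alpha-f_k)$. By Proposition \ref{prop:variation}, it agrees with $R_\alpha\rtimes_\tau T_p$ outside a set of area at most $2^{1-n}$. Taking limits in the identity
\[
V_{n,p}R_\alpha V_{n,p}^{-1}=K_{n,p}\bigl(U_{n,p}R_\alpha U_{n,p}^{-1}\bigr)K_{n,p}^{-1},
\]
in the topological group $\aut(\T^2)$, we obtain $\Phi_p=K_p(R_\alpha\rtimes_\tau T_p)K_p^{-1}$.
\end{proof}

\section{Coding trees by mixing transformations}\label{sec:coding}
We now construct the compact family to which Theorem \ref{thm:models} will be applied.

\subsection{Trees and triples}
Consider the compact zero-dimensional space
\[
\mathcal T=\prod_{n\geq1}\{0,\dots,n-1\}.
\]
We regard $G\in\mathcal T$ as the tree on $\N$ whose $n$-th edge joins $n$ and $G(n)$.

\begin{remark}\label{rem:relabel}
Every tree on $\N$ can be relabeled as an element of $\mathcal T$ in a Borel way. List the vertex $0$ first, and at each later step list the least new vertex adjacent to a listed one. By connectedness every vertex is eventually listed. As there are no cycles, each vertex after the first has exactly one earlier neighbor.
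\end{remark}

We give the $n$-th edge a label $n^*$, and we let $I=\N\sqcup\{n^*:n\geq1\}$. The \emph{triples} of $G$ are the sets
\[
c_n^G=\{n,G(n),n^*\}\subset I,\qquad n\geq1.
\]
The finite subsets of $I$ form a vector space over $\F$ under symmetric difference, and its dual is $\F^I$. Let $C_G$ be the span of the triples of $G$, and let $L_G\subset\F^I$ be its annihilator. A finite set $c$ belongs to $C_G$ if and only if $\sum_{i\in c}\ell_i=0$ for all $\ell\in L_G$.

\begin{proposition}\label{prop:weights}
The only nonempty members of $C_G$ with at most three elements are the triples of $G$.
\end{proposition}
\begin{proof}
A sum of $k\geq1$ distinct triples contains $k$ labels. It also contains the leaves of the finite forest formed by the corresponding edges, and there are at least two of these. So it has at least $k+2$ elements.
\end{proof}

\begin{proposition}\label{prop:triples}
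Let $G,H\in\mathcal T$, and let $\iota\colon I\to I$ be an injection that maps each triple of $G$ onto a triple of $H$. Then $G$ embeds in $H$. If $\iota$ is a bijection, then $G$ and $H$ are isomorphic.
\end{proposition}
\begin{proof}
An element of $I$ lies in more than one triple exactly when it is a vertex that is not a leaf. So $\iota$ sends these vertices of $G$ to vertices. Since $G$ is infinite and connected, no edge joins two leaves.

Suppose that $a$ is a leaf of $G$, that it lies on the $n$-th edge, and that $\iota(a)$ is a label. A triple contains exactly one label, so $\iota(n^*)$ is a vertex. We exchange the values $\iota(a)$ and $\iota(n^*)$. This changes the image of no triple, because $a$ and $n^*$ lie only in $c_n^G$. The exchanges for different leaves are disjoint, so we can perform all of them.

Now $\iota$ sends vertices to vertices. It therefore sends labels to labels, and the endpoints of an edge to the endpoints of an edge. Thus $\iota|_\N$ is an embedding, and it is onto $\N$ if $\iota$ is onto $I$.
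\end{proof}

\subsection{The transformations $T_G$}
Let $Q$ and $Z$ be as in Theorem \ref{thm:MSJ}. For $z=(z^0,z^1)\in Z^2$ off the diagonal, let $w(z)$ be the same pair written in increasing order. Let $\epsilon(z)\in\F$ be $0$ if $z=w(z)$ and $1$ otherwise. Under Lebesgue measure, $w$ is uniform on $W=\{z:z^0<z^1\}$, and $\epsilon$ is uniform and independent of $w$. For $\omega\in W$ put
\[
\bar Q(\omega)=w((Q\times Q)\omega),\qquad\varphi(\omega)=\epsilon((Q\times Q)\omega).
\]
In the coordinates $(w,\epsilon)$, the map $Q\times Q$ becomes $(\omega,e)\mapsto(\bar Q\omega,e+\varphi(\omega))$.

Let $X=W^I\times\prod_{n\geq1}\F$, and let $\mu$ be the product of the uniform measures. For $G\in\mathcal T$ we define $T_G\in\aut(X,\mu)$ by
\[
T_G\bigl((\omega_i)_{i\in I},(\eta_n)_{n\geq1}\bigr)=\Bigl((\bar Q\omega_i)_{i\in I},\ \bigl(\eta_n+\textstyle\sum_{i\in c_n^G}\varphi(\omega_i)\bigr)_{n\geq1}\Bigr).
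\]
Let $\Omega=(Z^2)^I$ carry the product measure, and let $\hat Q$ act on it by $Q$ in every coordinate. Define $\pi_G\colon\Omega\to X$ by
\[
\pi_G(z)=\Bigl((w(z_i))_{i\in I},\ \bigl(\textstyle\sum_{i\in c_n^G}\epsilon(z_i)\bigr)_{n\geq1}\Bigr).
\]

\begin{proposition}\label{prop:family}
The map $\pi_G$ is a factor map from $\hat Q$ to $T_G$. Each $T_G$ is mixing and has zero entropy, and $G\mapsto T_G$ is continuous.
\end{proposition}
\begin{proof}
The relation $\pi_G\circ\hat Q=T_G\circ\pi_G$ follows from the formula for $Q\times Q$ above. The $n$-th sum in $\pi_G$ contains the term $\epsilon(z_{n^*})$, which appears in no other sum. So these sums are uniform, independent, and independent of the $w(z_i)$. Hence $\pi_G$ carries the measure of $\Omega$ to $\mu$. Mixing and zero entropy pass from $Q$ to $\hat Q$ and then to its factors.

If $f\in L^2(\mu)$ depends on finitely many coordinates, then $f\circ T_G$ is a locally constant function of $G$. Such functions $f$ are dense, and continuity follows.
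\end{proof}

Each $\ell\in\F^I$ acts on $\Omega$ by exchanging the two entries of $z_i$ whenever $\ell_i=1$. This map preserves the measure, fixes $w(z_i)$, and adds $\ell_i$ to $\epsilon(z_i)$. Therefore
\begin{equation}\label{eq:symmetries}
\pi_G\circ\ell=\pi_G\ \text{almost everywhere}\iff\ell\in L_G.
\end{equation}

\begin{theorem}\label{thm:coding}
Let $G,H\in\mathcal T$. Then $T_G\preceq T_H$ if and only if $G$ embeds in $H$, and $T_G$ is isomorphic to $T_H$ if and only if $G$ is isomorphic to $H$.
\end{theorem}
\begin{proof}
Let $\iota$ be an embedding of $G$ in $H$, sending the $n$-th edge of $G$ to the $\sigma(n)$-th edge of $H$. Extend it to $I$ by $\iota(n^*)=\sigma(n)^*$. Then $\iota(c_n^G)=c_{\sigma(n)}^H$, so
\[
\bigl((\omega_i)_i,(\eta_n)_n\bigr)\mapsto\bigl((\omega_{\iota(i)})_i,(\eta_{\sigma(n)})_n\bigr)
\]
is a factor map from $T_H$ to $T_G$. It is invertible if $\iota$ is an isomorphism.

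Conversely, let $\psi$ be a factor map from $T_H$ to $T_G$. Both $\psi\circ\pi_H$ and $\pi_G$ are factor maps from $\hat Q$ to $T_G$. The relatively independent joining of two copies of $\hat Q$ over this common factor is carried by the pairs $(z,y)\in\Omega^2$ with
\begin{equation}\label{eq:lift}
\pi_G(y)=\psi(\pi_H(z)).
\end{equation}
Since $\hat Q$ is ergodic, almost every ergodic component is again a joining carried by this set. Fix one such component $\lambda$. It is an ergodic joining of countably many copies of $Q$, with coordinates $z_i^a$ and $y_i^a$ for $i\in I$ and $a\in\{0,1\}$.

Fix $i\in I$. By \eqref{eq:lift}, the unordered pair $\{y_i^0,y_i^1\}$ is a function of $\pi_H(z)$. Given $z$, each of $y_i^0$ and $y_i^1$ thus takes at most two values. Their laws are nonatomic, so neither is independent of $z$. By Theorem \ref{thm:MSJ}, each is linked to a coordinate of $z$, say
\[
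y_i^0=Q^kz_j^a,\qquad y_i^1=Q^{k'}z_{j'}^{a'}\qquad\lambda\text{-almost everywhere}.
\]
We claim that $(j',a',k')=(j,1-a,k)$. By Proposition \ref{prop:weights} we have $\{j\}\notin C_H$, so some $\ell\in L_H$ has $\ell_j=1$. The set $\{Q^kz_j^a,Q^{k'}z_{j'}^{a'}\}$ is a function of $\pi_H(z)$. By \eqref{eq:symmetries}, it is almost surely unchanged when $z$ is replaced by $\ell z$. Hence it almost surely contains $Q^kz_j^{1-a}$. Distinct coordinates of $z$ are independent and nonatomic, so almost surely they lie on distinct $Q$-orbits. This forces $(j',a')=(j,1-a)$, and then $k'=k$ because $Q$ is aperiodic.

Put $\iota(i)=j$. We have shown that $y_i$ is obtained from $z_{\iota(i)}$ by a fixed power of $Q\times Q$, possibly followed by the exchange of the two entries. The map $\iota\colon I\to I$ is injective, because the $y_i$ are independent. These formulas define a map $\Lambda\colon\Omega\to\Omega$ such that $y=\Lambda(z)$ almost everywhere. It satisfies
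\[
\pi_G\circ\Lambda=\psi\circ\pi_H\qquad\text{and}\qquad\Lambda\circ\ell=\ell^\iota\circ\Lambda\quad\text{for all }\ell\in\F^I,
\]
where $\ell^\iota_i=\ell_{\iota(i)}$. For $\ell\in L_H$ we deduce that
\[
\pi_G\circ\ell^\iota\circ\Lambda=\psi\circ\pi_H\circ\ell=\psi\circ\pi_H=\pi_G\circ\Lambda.
\]
As $\Lambda$ preserves the measure, \eqref{eq:symmetries} gives $\ell^\iota\in L_G$. In other words, every $\ell\in L_H$ annihilates $\iota(c_n^G)$, so $\iota(c_n^G)\in C_H$ for all $n$. This set has three elements, so it is a triple of $H$ by Proposition \ref{prop:weights}. By Proposition \ref{prop:triples}, $G$ embeds in $H$.

Suppose finally that $\psi$ is an isomorphism. Then \eqref{eq:lift} also says that $\pi_H(z)$ is a function of $y$, so no $z_j$ is independent of $y$. But $y$ is a function of the $z_j$ with $j\in\iota(I)$. Thus $\iota$ is a bijection, and Proposition \ref{prop:triples} shows that $G$ and $H$ are isomorphic.
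\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
All the pieces are now in place, and we restate each main theorem before proving it.

\begin{theorem}[Theorem \ref{thm:trees}]\label{thm:trees-section}
There is a Borel map $G\mapsto\Phi_G$ from trees on $\N$ to $\mathcal A$ such that $\Phi_G\preceq\Phi_H$ if and only if $G$ embeds in $H$, and $\Phi_G$ is isomorphic to $\Phi_H$ if and only if $G$ is isomorphic to $H$.
\end{theorem}
\begin{proof}
By Remark \ref{rem:relabel}, it suffices to define the map on $\mathcal T$. By Proposition \ref{prop:family}, Theorem \ref{thm:models} applies to the family $(T_G)_{G\in\mathcal T}$. It gives one admissible sequence and a continuous map $G\mapsto\Phi_G\in\mathcal D$ such that $\Phi_G$ is isomorphic to $R_\alpha\rtimes_\tau T_G$ for every $G$. Each $T_G$ is ergodic, so $\Phi_G\in\mathcal A$ by Proposition \ref{prop:limit}. The two equivalences follow from Theorems \ref{thm:factors} and \ref{thm:coding}.
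\end{proof}

\begin{theorem}[Theorem \ref{thm:complete}]\label{thm:complete-section}
On $\mathcal A$, the factor relation is a complete analytic quasi-order and weak isomorphism is a complete analytic equivalence relation. The same holds on the set of all ergodic transformations, and on the set of mixing transformations of any given entropy $h\in[0,\infty]$.
\end{theorem}
\begin{proof}
Both relations are analytic, as noted in Section \ref{sec:preliminaries}. An equivalence relation is a symmetric quasi-order, so a reduction of it to $\preceq$ is also a reduction to weak isomorphism. By Theorem \ref{thm:LR}, it is therefore enough to reduce embeddability of trees to $\preceq$ on each class.

For $\mathcal A$ this is Theorem \ref{thm:trees-section}. For ergodic transformations, and for mixing transformations of zero entropy, it follows from Remark \ref{rem:relabel}, Proposition \ref{prop:family} and Theorem \ref{thm:coding}.

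For $h>0$, let $B$ be a Bernoulli shift of entropy $h$. Then $T_G\times B$ is mixing and has entropy $h$. Clearly $T_G\preceq T_H$ implies $T_G\times B\preceq T_H\times B$. Conversely, if $T_G\times B\preceq T_H\times B$, then $T_G$ is a zero entropy factor of $T_H\times B$. It is thus a factor of the Pinsker factor of $T_H\times B$, which is $T_H$.
\end{proof}

\begin{theorem}[Theorem \ref{thm:consequences}]\label{thm:consequences-section}
Some element of $\mathcal A$ has a weak isomorphism class which is not Borel. Weak isomorphism on $\mathcal A$ does not reduce to the orbit equivalence relation of any Borel action of a Polish group, so it is strictly above isomorphism of ergodic transformations. Moreover, isomorphism of countable graphs reduces to isomorphism on $\mathcal A$ by a map whose values are all weakly isomorphic.
\end{theorem}
\begin{proof}
Let $A\subset\R$ be analytic and not Borel. The equivalence relation whose classes are $A$ and the singletons outside $A$ is analytic. By Theorem \ref{thm:complete-section} it has a reduction $f$ to weak isomorphism on $\mathcal A$. For $a\in A$, the class of $f(a)$ has preimage $A$, so it is not Borel.

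Orbits of Borel actions of Polish groups are Borel \cite[Theorem 15.14]{Ke95}. A relation that reduces to such an action therefore has Borel classes. This rules out a reduction of weak isomorphism to any of them, and in particular to the conjugation action of $\aut(\T,m_\T)$. In the other direction, isomorphism is analytic, so it reduces to weak isomorphism on $\mathcal A$.

For the last assertion, let $G_\infty$ be the countable tree in which every vertex has infinite degree. Given a countable rooted tree $G$, subdivide each edge once and join the root to a vertex of $G_\infty$ by a path of length two. Call the resulting tree $G'$; it can be placed on $\N$ in a Borel way. The vertices of $G_\infty$ are exactly the vertices of $G'$ that have infinite degree and have a neighbor of infinite degree. The root of $G$ is the only vertex at distance two from this set. Hence $G'$ determines the rooted tree $G$ up to isomorphism. Every countable tree embeds in $G_\infty$, so all the trees $G'$ embed in each other. By Theorems \ref{thm:FS} and \ref{thm:trees-section}, the map $G\mapsto\Phi_{G'}$ gives the required reduction.
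\end{proof}

In positive entropy our examples store the tree in their Pinsker factor. They say nothing about the class closest to Sinai's theorem, which we leave open.

\begin{question}
Is weak isomorphism of $K$-automorphisms of a given entropy a complete analytic equivalence relation?
\end{question}

\end{document}
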